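\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\hgt}{\operatorname{ht}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\begin{document}
\title{Double Recurrence Along Polynomials and Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be an invertible measure-preserving map of a probability space, and let $f,g$ be bounded. We prove that for arbitrary integer polynomials $P_1,P_2$ the averages
\[
\frac1N\sum_{n\le N}w(n)\,T^{P_1(n)}f\cdot T^{P_2(n)}g
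\]
converge almost surely when $w$ is $1$ or the von Mangoldt function. The case $P_1=-P_2=n^2$ answers a question of Fornal and Krause. The new case is that of equal degrees, and there we allow a general class of arithmetic weights. In degree one their major arc coefficients need only decay like $q^{-1/2-\epsilon}$, in place of $q^{-1+o(1)}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns almost sure convergence of bilinear ergodic averages. Throughout, $(X,\mu)$ is a probability space, $T$ is an invertible measure-preserving map, $Tf=f\circ T$, and $p_n$ is the $n$th prime. Our starting point is the following result. Its first half is due to Bourgain \cite{B90} and its second to Fornal and Krause \cite{FK}.

\begin{theorem}
For $a,b\in\Z$ and $f,g\in L^\infty(X)$, the averages
\[
\frac1N\sum_{n\le N}T^{an}f\cdot T^{bn}g,\qquad \frac1N\sum_{n\le N}T^{ap_n}f\cdot T^{bp_n}g
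\]
converge almost surely.
\end{theorem}

Problem 4 of \cite{FK} asks for the same conclusion for $T^{n^2}f\cdot T^{-n^2}g$. We show that any two polynomials may be used.

\begin{theorem}\label{t:poly}
For all $P_1,P_2\in\Z[n]$ and $f,g\in L^\infty(X)$, the averages
\[
\frac1N\sum_{n\le N}T^{P_1(n)}f\cdot T^{P_2(n)}g,\qquad \frac1N\sum_{n\le N}T^{P_1(p_n)}f\cdot T^{P_2(p_n)}g
\]
converge almost surely.
\end{theorem}

For distinct positive degrees this is known \cite{KMT,KMPWW,KMTT,MWW}, and we quote those results. We prove the case of equal degrees, with general weights.

\begin{definition}
A weight $w:\mathbb N\to\mathbb C$ is \emph{$(\sigma,s,A)$-admissible} if there are coefficients with $|S(a/q)|\lesssim q^{-\sigma}$ and cutoffs $M(N)\le N^{o(1)}$ such that
\[
\|w-w_{\le M(N)}\|_{U^s[N]}\lesssim(\log N)^{-A},\qquad
w_{\le M}(n):=\sum_{q\le M}\ \sum_{a\in(\Z/q)^\times}S(a/q)e^{2\pi i an/q}.
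\]
\end{definition}

Our main result is the following.

\begin{theorem}\label{t:main}
For each $d\ge2$ there are $\sigma_d<1$ and $s_d\ge 3$ with the following property. Let $P_1,P_2\in\Z[n]$ have the same degree $d$, and let $w$ be $(\sigma,s,A)$-admissible, where either
\begin{enumerate}
\item[(i)] $d=1$, $\sigma>1/2$, $s\ge3$ and $A>2^{2-s}$; or
\item[(ii)] $d\ge2$, $\sigma\ge\sigma_d$, $s=s_d$ and $A>1/2$.
\end{enumerate}
Then for all $f,g\in L^\infty(X)$ the averages
\[
B_N^w(f,g):=\frac1N\sum_{n\le N}w(n)\,T^{P_1(n)}f\cdot T^{P_2(n)}g
\]
converge almost surely.
\end{theorem}

Our estimates also answer Problem 2 of \cite{FK} for the primes, in the whole range of Lacey's unweighted theorem \cite{La}.

\begin{theorem}\label{t:range}
Let $a,b$ be distinct nonzero integers, and let $p,q>1$ satisfy $1/p+1/q<3/2$. For $f\in L^p(X)$ and $g\in L^q(X)$, the averages $\frac1N\sum_{n\le N}T^{ap_n}f\cdot T^{bp_n}g$ converge almost surely.
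\end{theorem}

We make three remarks.
\begin{enumerate}
\item The main theorem of \cite{FK} is case (i) under two further hypotheses: $|S(a/q)|\lesssim q^{o(1)-1}$, and a bound on the averages of $|w|$. Single averages are included by taking $g=1$. Our proof does not use that theorem, or Bourgain's.
\item The exponent $1/2$ is the limit of our single scale estimate. For prime $q$, the weight $e^{2\pi in^2/q}$ has coefficients of size $q^{-1/2}$, and testing on quadratic phases shows that its bilinear operator does not decay in $q$.
\item Some condition on $A$ is needed. By \cite{BK}, even single averages can diverge when $S=0$ and $A<2^{-s}$.
\end{enumerate}

\subsection{History}
Bourgain proved the pointwise ergodic theorem along polynomials \cite{B89} and the double recurrence theorem \cite{B90}. Quantitative forms of the latter appear in \cite{DOP,BD}. Krause, Mirek and Tao \cite{KMT} treated the pair $(n,P(n))$ with $\deg P\ge2$. Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} treated all families of distinct degrees, and the versions along the primes are in \cite{KMTT,MWW}. For mixing systems, linear averages of every length are treated in the preprint \cite{OA}.

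With distinct degrees, only frequencies near rationals contribute. For a pair $(aP,bP)$ every frequency can contribute. The closest work to ours is \cite{FK}, which, following \cite{F+}, combines this difficulty with an arithmetic weight when $P$ is linear.

\subsection{Proof Overview}
Suppose that the leading coefficients of $P_1,P_2$ differ. The proof has three steps.

First, at one scale the average is small unless both functions have a large Fourier coefficient. For bounded functions we prove this by passing to nilsequences and lowering their step, in the manner of \cite{PSS,Le2,AS}. Iterating an averaging operator extends the result to $L^2$ functions.

Second, on each dyadic interval we write $f$ and $g$ as a trigonometric polynomial, plus an $L^2$ error of size $\tau$, plus a function with Fourier coefficients $O(\delta)$. We arrange that the average of the two polynomials barely depends on the scale. As the interval shrinks to a typical point, the polynomials change only $O(\tau^{-2}\log^3(1/\delta))$ times. Selecting frequencies by energy and pruning those that collide are ideas from \cite{B90}, developed in \cite{FK}. The new feature is the exponent $2$ together with a logarithmic loss.

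Third, the averages improve $L^2$ to $L^p$ for some $p>2$. Among $M$ scales, the largest contribution of the errors therefore has size about $M^{1/p}\tau$. Taking $\tau$ slightly above $M^{-1/2}$ replaces $M$ scales by $M^{1-\gamma}$ scales at a cost $M^{-\gamma}$. We repeat this until boundedly many scales remain.

\subsection{Structure}
Sections \ref{s:pre} and \ref{s:weights} contain notation and estimates for weights. The three steps occupy \S\ref{s:single}, \S\ref{s:energy} and \S\ref{s:compress}. We deduce the theorems in \S\ref{s:proof}, and treat equal leading coefficients in \S\ref{s:rest}.

\subsection{Open Problems}
Our arguments leave the following questions open.
\begin{problem}
Does Theorem \ref{t:main} hold for every $\sigma>1/2$ when $d\ge2$? Can it fail for $d=1$ and $\sigma=1/2$?
\end{problem}
\begin{problem}
Does Theorem \ref{t:poly} hold for three functions, or for two commuting transformations?
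\end{problem}

\section{Preliminaries}\label{s:pre}

\subsection{General Notation}
We write $e(t)=e^{2\pi it}$, $e_\xi(n)=e(\xi n)$ and $[N]=\{1,\dots,N\}$. The symbol $\E$ denotes an average, and $\|\xi\|$ is the distance from $\xi$ to $\Z$. For $Q$ a power of two, $\RR_Q$ is the set of rationals in $\mathbb T=\mathbb R/\Z$ with denominator in $(Q/2,Q]$, and $\RR_{\le Q}$ is the set with denominator at most $Q$.

Once a length $L$ is specified, functions on $\Z$ are measured by
\[
\|f\|_p=\Big(\frac1L\sum_x|f(x)|^p\Big)^{1/p},\qquad \|f\|_u=\sup_\xi\frac1L\Big|\sum_xf(x)e(-\xi x)\Big|.
\]
For an interval $I$, the norms $L^p(I)$ and $u(I)$ are those of $f1_I$ with $L=|I|$. Implicit constants, and the constants $c,C>0$, may depend on the polynomials, the weight and the fixed exponents.

\subsection{Weyl Sums}
We use Weyl's inequality in the following form \cite[\S4]{GT}. If $|\E_{n\in[N]}e(\sum_{j=1}^d\zeta_jn^j)|\ge\epsilon$, then some positive integer $q\lesssim\epsilon^{-C_d}$ satisfies $\|q\zeta_j\|\lesssim\epsilon^{-C_d}N^{-j}$ for all $j$.

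Let $\nu_P$ be the law of $P(n)$ for $n\in[N]$, where $\deg P=d$. Summing over level sets gives an integer $m=m(d)$ with
\begin{equation}\label{e:moment}
\int_{\mathbb T}|\widehat{\nu_P}|^{2m}\lesssim N^{-d}.
\end{equation}
Since the exponent is even, the same bound holds for every complex measure dominated by $\nu_P$. By the H\"older and Hausdorff--Young inequalities, with $L=N^d$,
\begin{equation}\label{e:improve}
\frac1L\sum_x(\nu_P*|f|)(x)\,|g(x)|\lesssim\|f\|_{q_0}\|g\|_{q_0},\qquad \frac1{q_0}=\frac12+\frac1{4m}.
\end{equation}

\subsection{Gowers Norms}
Put $\Delta_h\theta(n)=\theta(n)\overline{\theta(n+h)}$ and
\[
\|\theta\|_{U^s(\Z)}^{2^s}=\sum_{n,h_1,\dots,h_s}\Delta_{h_1}\cdots\Delta_{h_s}\theta(n),\qquad
\|\theta\|_{U^s[N]}=\frac{\|\theta1_{[N]}\|_{U^s(\Z)}}{\|1_{[N]}\|_{U^s(\Z)}}.
\]
The next lemma is a maximal form of known inequalities; see \cite{Te} and \cite[\S5.4]{FK}.

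\begin{lemma}\label{l:gvn}
Let $P_1,P_2$ have degree at most $d$, and let $|f|,|g|\le1$. There is $s_d\ge3$ such that, for $(s,p)=(s_d,2)$ and every $\theta:[N]\to\mathbb C$,
\[
\Big\|\max_{N'\le N}\frac{N'}N|B_{N'}^\theta(f,g)|\Big\|_{L^p(X)}\lesssim\|\theta\|_{U^s[N]}.
\]
If $d=1$, this also holds for every $s\ge3$ with $p=2^{s-2}$.
\end{lemma}

\begin{proof}
First take $N'=N$. Expanding the square gives
\[
|B_N^\theta(f,g)|^2=\frac1N\sum_hB_N^{\Delta_h\theta}(f_h,g_h)\qquad(d=1),
\]
with $|f_h|,|g_h|\le1$. Integration and the spectral theorem give the case $d=1$, $s=3$. Taking $L^p$ norms passes from $(s,p)$ to $(s+1,2p)$.

For general $d$ we use PET induction \cite{Be}. Consider $\int\E_n\theta(n)\prod_{i\le l}T^{R_i(n)}f_i$, where $|f_i|\le1$ and $\deg R_i\le d$. If every $R_i$ is constant, this is bounded by $\|\theta\|_{U^1[N]}$. Otherwise Cauchy--Schwarz removes the constant polynomials. It bounds the square by $N^{-1}\sum_{|h|<N}$ of similar integrals, with weight $\Delta_h\theta$ and polynomials $R_i(n)-R_1(n)$ and $R_i(n+h)-R_1(n)$. Here $R_1$ is a remaining polynomial of least degree. For every $h$, the vector counting the distinct leading coefficients in degrees $d,\dots,1$ has decreased lexicographically. Induction and H\"older's inequality give the bound $\|\theta\|_{U^s[N]}$, with $s$ and the constant depending only on $d$ and $l$. The same step bounds the $L^2$ norm.

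These bounds do not depend on the coefficients, so they hold on every interval $J$ in place of $[N]$. For disjoint intervals $J$,
\[
\sum_J\|\theta1_J\|_{U^s(\Z)}^{2^s}\lesssim\|\theta\|_{U^s(\Z)}^{2^s}.
\]
To see this, apply Rubio de Francia's $L^4$ inequality \cite{RdF} to the Fourier transform of $\Delta_{h_1}\cdots\Delta_{h_{s-2}}\theta$, and sum over the $h_i$.

We may assume that $N$ is a power of two. Summing over the dyadic intervals of length $\rho N$, H\"older's inequality now gives
\[
\sum_J\|B_N^{\theta1_J}(f,g)\|_{L^p}^p\lesssim\rho^{\,p-1-ps/2^s}\|\theta\|_{U^s[N]}^p\le\rho^{1/4}\|\theta\|_{U^s[N]}^p.
\]
Each $[N']$ is a union of dyadic intervals of distinct lengths, so we may sum over $\rho$.
\end{proof}

\section{Estimates for Admissible Weights}\label{s:weights}

We may assume $\sigma\le1$. A \emph{$Q$-slice} is a function $v=\sum_{r\in\RR_Q}S(r)e_r$ with $|S(r)|\le Q^{-\sigma}$. Trivially $|v|\le Q^2$.

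\begin{lemma}\label{l:slice}
Fix $j\ge1$ and $s\ge2$. The equation $r_1+\dots+r_{2j}=0$ has $O(Q^{2j}\log^C(2Q))$ solutions in $\RR_Q$. For $N\ge(2Q)^C$, every $Q$-slice satisfies
\[
\|v\|_{L^{2j}[N]}\lesssim Q^{1-\sigma}\log^C(2Q),\qquad \|v\|_{U^s[N]}\lesssim Q^{1-\sigma-2^{-s-1}}.
\]
\end{lemma}

\begin{proof}
Fix denominators $q_i$ with least common multiple $R$. The sum map on $\prod_i(q_i^{-1}\Z/\Z)$ has image of size $R$, so its kernel has size at most $Q^{2j}/R$. Each $q_i$ divides $R$. Summing over $R\le Q^{2j}$, the usual moment bounds for the divisor function give the count.

Now expand either norm. Terms with a nonzero frequency contribute $O(Q^C/N)$ in total. This proves the first norm bound.

For the second we must count solutions of $\sum_{\omega\in\{0,1\}^s}r_\omega\cdot(1,\omega)=0$ in $\mathbb T^{s+1}$. If there is a solution with denominators $q_\omega$, then each maximal prime power dividing their least common multiple $R$ divides at least two of them. Any two of the vectors $(1,\omega)$ have a $2\times2$ minor equal to $\pm1$. The corresponding homomorphism therefore has image of size at least $R^2$. So there are at most $Q^{2^s}\sum_{R>Q/2}R^{o(1)-2}\lesssim Q^{2^s-1/2}$ solutions.
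\end{proof}

Let $\Lambda$ be the von Mangoldt function. Define $\Lambda_{\le M}$ by $S(a/q)=\boldsymbol\mu(q)/\phi(q)$, where $\boldsymbol\mu$ is the M\"obius function. We need the approximation of \cite[Proposition 3.1]{F+} for all $s$, and include a derivation.

\begin{proposition}\label{p:primes}
Let $M$ be the largest power of two below $z=\exp(\log^{1/10}N)$. For all $s,A,j$,
\[
\|\Lambda-\Lambda_{\le M}\|_{U^s[N]}\lesssim\log^{-A}N,\qquad \|\Lambda-\Lambda_{\le M}\|_{L^{2j}[N]}\lesssim\log^{C_j}N.
\]
In particular, $\Lambda$ is $(\sigma,s,A)$-admissible for all $\sigma<1$, $s$ and $A$.
\end{proposition}

\begin{proof}
The second bound follows from Lemma \ref{l:slice}. Let $W=\prod_{p<z}p$ and $\Lambda_z(n)=\frac W{\phi(W)}1_{(n,W)=1}$. Leng's uniformity estimate \cite{Le}, the bound for the Siegel correction in \cite{TT}, and Siegel's theorem give $\|\Lambda-\Lambda_z\|_{U^s[N]}\lesssim\log^{-A}N$.

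The fundamental lemma of the sieve \cite[Lemma 6.3]{IK} provides
\[
\nu(n)=\frac W{\phi(W)}\sum_{k\mid n,\ k\le D}\lambda_k\ \ge\ \Lambda_z(n),\qquad|\lambda_k|\le1,\quad D=\exp(\log^{3/5}N).
\]
The mean of $\nu-\Lambda_z$ is $O(\epsilon)$, where $\epsilon=\exp(-\log^{1/2}N)$, both on $[N]$ and on a full period. All moments of $\nu$ on $[N]$ are bounded by powers of $\log N$. Interpolation thus gives $\|\nu-\Lambda_z\|_{U^s[N]}\lesssim\epsilon^c$.

The Fourier coefficient of $\nu$ at $a/q$ is $\boldsymbol\mu(q)/\phi(q)+O(\epsilon)$ for $q\le M$. It is always $O(q^{-1}\log^2N)$, and it vanishes for $q>D$. By Lemma \ref{l:slice} with $\sigma=1$,
\[
\|\nu-\Lambda_{\le M}\|_{U^s[N]}\lesssim M^2\epsilon+M^{-c}\log^2N.\qedhere
\]
\end{proof}

\section{Single Scale Estimates}\label{s:single}

In this section $L=N^d$. We write $\Omega$ for an interval $[-CL,CL]$, where $C$ may grow from line to line.

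\subsection{An Inverse Theorem}
Let $P_0,P_1,P_2\in\Z[n]$ have degree at most $d$, and suppose that their coefficients $\alpha_0,\alpha_1,\alpha_2$ of $n^d$ are distinct. For an arithmetic progression $J\subset[N]$, set
\[
\TT(f_0,f_1,f_2)=\frac1{LN}\sum_{x\in\Z}\sum_{n\in J}\prod_{i=0}^2f_i(x+P_i(n)).
\]

\begin{proposition}\label{p:inverse}
Let $t\ge2$ and $N\ge\exp(t^C)$. Suppose that the $f_i$ are supported in $\Omega$, that $\|f_0\|_2,\|f_1\|_2,\|f_2\|_\infty\le1$, and that $|\TT(f_0,f_1,f_2)|\ge e^{-t}$. Then $\|f_0\|_u\ge\exp(-t^C)$.
\end{proposition}

By a shift of $x$ we may assume $P_0=0$. Call a quantity \emph{moderate} if its size is at most $\exp(t^{O(1)})$, and \emph{substantial} if its size is at least $\exp(-t^{O(1)})$. By hypothesis, $N$ exceeds every moderate quantity below.

We use the terminology of \cite{Le} for nilmanifolds. A nilsequence $F(g(y)\Gamma)$ on $G/\Gamma$ is \emph{tame} if it has degree $O(1)$, dimension $t^{O(1)}$, and moderate complexity and Lipschitz norm. We write $G_{(s)}$ for the $s$th term of the lower central series. A real polynomial in $(x,n)$ is \emph{major} if there is a moderate integer $q\ge1$ such that $\|q\beta\|L^jN^l$ is moderate for each of its nonconstant terms $\beta x^jn^l$. A polynomial in one variable is regarded as a polynomial in $x$.

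We use four known results. In the last three, $G$ has step at most $s$.
\begin{enumerate}
\item[(N1)] A $1$-bounded function on $\Omega$ with a substantial Gowers norm of bounded order has substantial correlation with a $1$-bounded tame nilsequence \cite[Theorem 1.2]{LSS}.
\item[(N2)] Up to any substantial uniform error, a tame $F$ is a sum of moderately many tame functions, each with a moderate \emph{vertical frequency} $\chi$. This means that $F(zx)=e(\chi(z))F(x)$ for $z\in G_{(s)}$. See \cite[Appendix A]{Le}.
\item[(N3)] Let $F$ be tame with moderate vertical frequency $\chi\ne0$, and let $\mathbf g$ be a polynomial sequence in two variables. Suppose that $|J|/N$ and the mean of $F(\mathbf g(x,n)\Gamma)$ on $\Omega\times J$ are substantial. Then there are at most $\dim G$ moderate horizontal characters $\eta$ such that each $\eta\circ\mathbf g$ is major, and $\chi([w_1,\dots,w_s])=0$ for all $w_i$ in their common kernel. This is the main theorem of \cite{Le}. It is stated there for boxes, and the affine change of variables costs a moderate factor.
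\item[(N4)] Let $F(g(y)\Gamma)$ be tame. Let $G'$ be the common kernel of $t^{O(1)}$ moderate horizontal characters $\eta$, each with $\eta\circ g$ major, and suppose that $F$ is invariant under $G'_{(s)}$. For any substantial $\epsilon$, one can split $\Omega$ into moderately many progressions, on each of which $F(g(y)\Gamma)$ is within $\epsilon$ of a tame nilsequence of step at most $s-1$. Indeed, $g=\varepsilon g'\gamma$ with $\varepsilon$ smooth, $g'$ in $G'$ and $\gamma$ rational \cite[Lemma B.2]{LSS}. One freezes $\varepsilon$ and $\gamma\Gamma$, conjugates, and divides by $G'_{(s)}$ \cite[Lemma 3.10]{LSS}.
\end{enumerate}

\begin{lemma}\label{l:bounded}
If $f_0,f_1,f_2$ are $1$-bounded and supported in $\Omega$, and $\TT(f_0,f_1,f_2)$ is substantial, then $\|f_0\|_u$ is substantial.
\end{lemma}

\begin{proof}
\emph{Passing to nilsequences.} The common difference $q$ of $J$ is moderate, and $1_J$ is a difference of the indicators of two initial segments of a residue class. Parametrizing a segment gives polynomials with coefficients $O(q^d)$. By \cite[Theorem 1.6]{KKL}, each $f_i$ then has a substantial box norm of bounded order, along progressions of substantial density in $\Omega$. This uses that all differences $P_i-P_j$ have degree $d$. Enlarging the progressions, we see that each $f_i$ has a substantial Gowers norm.

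Write $\TT(f_0,f_1,f_2)=L^{-1}\sum f_2\mathcal D$, where $\mathcal D$ is $1$-bounded. By Cauchy--Schwarz, $\TT(f_0,f_1,\overline{\mathcal D})$ is substantial. So (N1) applies to $\mathcal D$, and we may replace $f_2$ by a tame nilsequence $\psi_2$. In the same way we replace $f_1$ by a tame $\psi_1$. Thus $\TT(f_0,\psi_1,\psi_2)$ is substantial.

Suppose that $\psi_i(y)=F_i(g_i(y)\Gamma_i)$ has step at most $s$ for $i=1,2$. We shall lower $s$ if $s\ge2$, and replace both sequences by characters if $s=1$. This suffices, because $|\TT(f_0,e_\xi,e_\theta)|\le\|f_0\|_u$.

\emph{Finding major polynomials.} By (N2) we may assume that $F_i$ has a vertical frequency $\chi_i$. By Cauchy--Schwarz in $x$, there is $n'\in J$ such that $\TT(1_\Omega\psi_0,\psi_1,\psi_2)$ is substantial, where
\[
\psi_0(x)=\overline{\psi_1(x+P_1(n'))\,\psi_2(x+P_2(n'))}.
\]
This is a tame nilsequence $F_0(g_0(x)\Gamma_0)$ on $G_0=G_1\times G_2$, with a vertical frequency $\chi_0$. Put $G=G_0\times G_1\times G_2$ and $\chi=\chi_0+\chi_1+\chi_2$. The map $\mathbf g(x,n)=(g_i(x+P_i(n)))_i$ is a polynomial sequence once each term of the filtration is repeated $d$ times.

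Suppose that $\varphi_i(y)=\sum_j\beta_{ij}y^j$ are polynomials for which $\sum_i\varphi_i(x+P_i(n))$ is major. The coefficient of $x^{j-l}n^{dl}$ in this sum is
\[
\binom jl\sum_i\alpha_i^l\beta_{ij}+\big(\text{a bounded integer combination of the }\beta_{ij'}\text{ with }j'>j\big).
\]
The matrix $(\alpha_i^l)_{0\le i,l\le2}$ is invertible. Downward induction on $j$, using $l=0,1,2$ for $j\ge2$ and $l=0,1$ for $j=1$, shows that
\begin{equation}\label{e:major}
\beta_{ij}y^j\ \ (j\ge2),\qquad \sum_i\varphi_i,\qquad\sum_i\alpha_i\varphi_i\qquad\text{are all major.}
\end{equation}

\emph{Lowering the step.} Let $s\ge2$. If $\chi=0$, take $G'=G$. Otherwise (N3) gives characters $\eta=(\eta_0,\eta_1,\eta_2)$, and \eqref{e:major} applies to $\varphi_i=\eta_i\circ g_i$. So both $\eta$ and $\tilde\eta=(\alpha_i\eta_i)_i$ are major along $g(y)=(g_i(y))_i$. Let $G'$ be the common kernel of all the $\eta$ and $\tilde\eta$.

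If $Y=(Y_i)_i$ lies in the Lie algebra of $G'$, then every $\eta$ annihilates both $Y$ and $(\alpha_iY_i)_i$. Take $Y^1,\dots,Y^s$ in this Lie algebra, and make this substitution in none, one or two of them. By (N3),
\[
\sum_i\alpha_i^l\,\chi_i([Y_i^1,\dots,Y_i^s])=0\qquad(l=0,1,2).
\]
Hence each $\chi_i$ vanishes on $G'_{(s)}$. By (N4), $\psi_1$ and $\psi_2$ are approximated on moderately many progressions by tame nilsequences of step at most $s-1$.

If $s=1$, then $\psi_i$ is a multiple of $e(\varphi_i)$, where $\varphi_i=\chi_i\circ g_i$. Now (N3) on the circle, together with \eqref{e:major}, shows that $\psi_i$ is approximated on moderately many progressions by multiples of a character.

In both cases we insert the approximations into $\TT(f_0,\psi_1,\psi_2)$ and select one progression for each function. The indicator of a progression is within any substantial $L^1(\Omega)$ distance of a combination of characters with moderate total mass. We may therefore replace each indicator in turn by a character. This completes the induction.
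\end{proof}

\begin{proof}[Proof of Proposition \ref{p:inverse}]
Define $S$ by $\TT(f,f_1,f_2)=L^{-1}\sum(Sf)f_1$. Then $|Sf|\le\nu_{P_1}*|f|$, and $\|Sf_0\|_2\ge e^{-t}$. Let $h=(S^*S)^mf_0$. By \eqref{e:moment},
\[
\|Sh\|_\infty\le\|h\|_\infty\le L\|f_0\|_1\int_{\mathbb T}|\widehat{\nu_{P_1}}|^{2m}\lesssim1.
\]
By the spectral theorem and H\"older's inequality,
\[
\TT(h,\overline{Sh},f_2)=\|Sh\|_2^2\ge\|Sf_0\|_2^{4m+2}.
\]
Lemma \ref{l:bounded} shows that $\|h\|_u$ is substantial.

For fixed $\xi$, the form $\TT(f,e_\xi,f_2)$ is given by convolution with a measure dominated by $\nu_{P_2}$. Plancherel's theorem, H\"older's inequality and \eqref{e:moment} bound it by $O(\|f\|_u^{1/m})$ when $\|f\|_2\le1$. Thus $\|Sf\|_u\lesssim\|f\|_u^{1/m}$. The same holds for $S^*$, using $P_2-P_1$. Both operators are $L^2$ contractions, so $2m$ applications give $\|h\|_u\lesssim\|f_0\|_u^c$.
\end{proof}

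\subsection{Decay for Slices}
For a $Q$-slice $v$ and real $\omega$, let $B_N^{v,\omega}$ be the average with weight $e(\omega n/N)v(n)$. Here we let it act on functions on $\Z$.

\begin{lemma}\label{l:decay}
Let $P_1,P_2$ have degree $d$ and distinct leading coefficients. Suppose that $\sigma>1/2$ if $d=1$, and that $\sigma\ge\sigma_d$ for a suitable $\sigma_d<1$ otherwise. There is $p>2$ such that, for $N\ge(2Q)^C$ and $f,g$ supported in $\Omega$,
\begin{align*}
\|B_N^{v,\omega}(f,g)\|_p&\lesssim Q^{-c}\min(\|f\|_2\|g\|_\infty,\ \|f\|_\infty\|g\|_2),\\
\|B_N^{v,\omega}(f,g)\|_{p/2}&\lesssim Q^{-c}\|f\|_2\|g\|_2.
\end{align*}
\end{lemma}

\begin{proof}
Let $d\ge2$. We describe a bound for $L^{-1}\sum h\,B_N^{v,\omega}(f,g)$ by the triple of reciprocal exponents of $(h,f,g)$. With $1/p=1/2-\epsilon$, the target triples are
\[
(\tfrac12+\epsilon,\tfrac12,0),\qquad(\tfrac12+\epsilon,0,\tfrac12),\qquad(2\epsilon,\tfrac12,\tfrac12).
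\]
The unweighted form is bounded at the permutations of $(1,0,0)$ and, by \eqref{e:improve}, of $(1/q_0,1/q_0,0)$. It is therefore bounded at every triple below their convex hull. For small $\epsilon=\epsilon(d)$, this includes $1+2\epsilon$ times each target.

H\"older's inequality in $n$ and Lemma \ref{l:slice} now bound the weighted form by $Q^{1-\sigma}\log^C(2Q)$ at $1+\epsilon$ times each target. At $(0,0,0)$, Lemma \ref{l:gvn} on a cyclic group of order $O(L)$ and Lemma \ref{l:slice} give the bound $Q^{1-\sigma-2^{-s_d-1}}$. Interpolation proves the lemma if $\sigma_d$ is close enough to $1$.

Now let $d=1$. The operator maps $L^2\times L^2$ to $L^\infty$ with norm $O(Q^2)$. By interpolation, it suffices to prove the bound $O_\epsilon(Q^{1/2-\sigma+\epsilon})$ from $L^2\times L^2$ to $L^2$.

Replace $1_{[N]}$ by a trapezoid whose ramps have length $(2Q)^{-6}N$. The error has norm $O(Q^{-4})$ into $L^1$ and $O(Q^2)$ into $L^\infty$, hence $O(Q^{-1})$ into $L^2$. Pass to $\Z/N'\Z$, where $N'\approx N$ is a large enough prime. Round the points of $\RR_Q$ to multiples of $1/N'$, obtaining a set $\RR'$. The Fourier transform of the weight is bounded by a positive combination of indicators of translates of $\RR'$, with total mass $O(Q^{-\sigma}\log(2Q))$. So it suffices to bound
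\[
\Sigma=\sum_{\xi_0+\xi_1+\xi_2=0}F_0(\xi_0)F_1(\xi_1)F_2(\xi_2)\,1_{\RR'+\zeta}(\alpha_1\xi_1+\alpha_2\xi_2)
\]
by $Q^{1/2+\epsilon}\prod_i\|F_i\|_{\ell^2}$, for $F_i\ge0$.

Trivially $\Sigma\le\|F_0\|_{\ell^\infty}\|F_1\|_{\ell^1}\|F_2\|_{\ell^1}$. As $N\ge(2Q)^C$, rounding creates no new additive relations of length $2j$. Lemma \ref{l:slice} and the Hausdorff--Young inequality thus give
\[
\Sigma\lesssim Q\log^C(2Q)\,\|F_0\|_{\ell^\infty}\|F_1\|_{\ell^q}\|F_2\|_{\ell^q},\qquad\frac1q=\frac12+\frac1{4j}.
\]
Both bounds hold for every ordering of the three functions. Interpolate the six bounds symmetrically, giving total weight $j/(2j-1)$ to the second kind. This reaches $(\frac12,\frac12,\frac12)$, and we take $j$ large.
\end{proof}

\section{Energy Increments}\label{s:energy}

Fix integers $a_j,b_j$ for $1\le j\le d$. Later they will be the coefficients of $P_1$ and $P_2$.

\begin{definition}
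A pair $(\xi,\theta)\in\mathbb T^2$ is \emph{$H$-critical between $L$ and $L'$} if, for some $j$ and some rational $r$ with denominator at most $H$,
\[
H^{-1}(L')^{-j/d}\le\|a_j\xi+b_j\theta-r\|\le HL^{-j/d}.
\]
\end{definition}

\begin{proposition}\label{p:branches}
Fix $C_1\ge40$. Let $\tau$ be sufficiently small, $0<\delta\le\tau^2$, and $H=\delta^{-C_1}$. Let $f,g$ be $1$-bounded on an interval $I_0$ whose length is a power of two. The intervals obtained from $I_0$ by repeated bisection can be divided into \emph{boundary intervals} and classes called \emph{branches}, and there is a set $E$ with $|E|\le\delta|I_0|$, so that the following hold.
\begin{enumerate}
\item[(a)] The boundary intervals have total length $O(\tau^{-2}\log^3(1/\delta)|I_0|)$, and include all intervals shorter than $H$. If $I\subset I'$ do not lie in a common branch, then $I\subset J\subset I'$ for some boundary interval $J$.
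\item[(b)] Each branch carries trigonometric polynomials $\phi_1,\phi_2$ whose coefficients have $\ell^1$ norm at most $\delta^{-3}$. If $I\subset I'$ lie in the branch, and $\xi,\theta$ are frequencies of $\phi_1,\phi_2$, then $(\xi,\theta)$ is not $H$-critical between $|I|$ and $|I'|$.
\item[(c)] On each interval $I\not\subset E$ of the branch, $f=\phi_1+h_1+u_1$ and $g=\phi_2+h_2+u_2$, where
\[
\|h_i\|_{L^2(I)}\lesssim\tau,\qquad\|u_i\|_{L^2(I)}\le2,\qquad\|u_i\|_{u(I)}\le2\delta.
\]
\end{enumerate}
\end{proposition}

The proof occupies this section. Averages over a partition are weighted by length.

\subsection{Selecting Frequencies}
Let $K=\lceil\delta^{-3}\rceil$ and $\mathbf f=(f,g)$. For finitely supported $c:\mathbb T\to\mathbb C^2$, put $\check c=\sum_\xi c(\xi)e_\xi$ and
\[
[c,c']_I=\E_I\langle\check c,\check c'\rangle+\delta^2\langle c,c'\rangle_{\ell^2},\qquad
\mathcal Q_I(c)=\E_I|\mathbf f-\check c|^2+\delta^2\|c\|_{\ell^2}^2.
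\]
Write $\|c\|_I^2=[c,c]_I$. Each of these quantities is the average of its values over any partition of $I$.

We define sets $\Xi_I\subset\mathbb T$ from the top down. Start with the set of the parent of $I$, or with the empty set if $I=I_0$. Let $c$ minimize $\mathcal Q_I$ among vectors supported on the current set. If the set has fewer than $K$ points and $|\E_I(\mathbf f-\check c)e_{-\xi}|>2\delta$ for some $\xi$, add $\xi$ and repeat. Call the final set $\Xi_I$ and the final minimizer $c_I$. Then
\begin{equation}\label{e:normal}
[c_I,c']_I=\E_I\langle\mathbf f,\check c'\rangle\quad\text{whenever }\operatorname{supp}c'\subset\Xi_I.
\end{equation}

Every minimizer has $\mathcal Q_I(c)\le2$. In particular $\|c_I\|_{\ell^1}\le\delta^{-3}$, and \eqref{e:normal} gives $\|c_I\|_I^2\le2$. At a point of the current set, the residual has coefficient $\delta^2c(\xi)$, of size less than $2\delta$. So each added point is new, and it lowers the minimum by at least $2\delta^2$. Hence $\mathcal Q_I(c_I)+2\delta^2\#\Xi_I$ is a nonnegative supermartingale with initial value at most $2$.

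Let $E$ be the union of the intervals with $\#\Xi_I=K$. Then $|E|\le\delta|I_0|$. For $I\not\subset E$, the pair $(u_1,u_2)=\mathbf f-\check c_I$ obeys the bounds in (c).

\subsection{Levels}
Join two points of $\Xi_I$ if their distance is at most $K^{10}/|I|$. The connected components are the \emph{$I$-clusters}. Define the height
\[
\hgt_L(\zeta)=\min_{a/q}\ q\,(1+L\|\zeta-a/q\|).
\]
It is even, nondecreasing in $L$, and satisfies $\hgt_L(\zeta+\zeta')\le\hgt_L(\zeta)\hgt_L(\zeta')$. Choose $\lambda$ with $H^{2d\lambda}=1.05$, and put
\[
Z_{I,j}(\zeta)=\sum_{\zeta'\in a_j\Xi_I\cup(-b_j\Xi_I)}\hgt_{|I|^{j/d}}(\zeta-\zeta')^{-\lambda},\qquad
Y_I(\xi)=\prod_{j=1}^dZ_{I,j}(a_j\xi)Z_{I,j}(-b_j\xi).
\]
For $\xi\in\Xi_I$, each factor lies in $[1,2K]$ and does not decrease as $I$ shrinks. A cluster has diameter at most $K^{11}/|I|$. By submultiplicativity, $Y_I$ varies on it by a factor of at most $H^{2d\lambda}=1.05$.

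Give each point of an $I$-cluster $\mathcal C$ the \emph{level}
\[
\lfloor\log_2\#\mathcal C\rfloor+\big\lfloor\log_{1.4}\max_{\mathcal C}Y_I\big\rfloor.
\]
There are $O(\log K)$ levels, and the level of a frequency does not decrease as $I$ shrinks. For $I\subset J$, call a $J$-cluster \emph{steady at $I$} if its level at $I$ equals its level at $J$. Otherwise call it \emph{rising at $I$}.

Let $G_0=(20K)^{2/\lambda}$, and let $G$ be the least power of two above $(2HG_0)^{2d}$. Then $\log G\lesssim\log^2(1/\delta)$.

\begin{lemma}\label{l:levels}
Let $I\subset J$. Distinct $J$-clusters that are steady at $I$ lie in distinct $I$-clusters. If $|I|\ge G$ and $\xi,\theta$ belong to steady clusters, then $(\xi,\theta)$ is not $H$-critical between $|I|$ and $|J|/G$.
\end{lemma}

\begin{proof}
When two clusters merge, the smaller one at least doubles in size. This proves the first claim.

Suppose that $(\xi,\theta)$ is critical, with index $j$ and rational $r$. Put $\zeta_1=a_j\xi$, $\zeta_2=-b_j\theta$, $L=|I|^{j/d}$ and $L'=|J|^{j/d}$. Then
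\[
\hgt_L(\zeta_1-\zeta_2)\le H^3,\qquad\hgt_{L'}(\zeta_1-\zeta_2)\ge G_0.
\]
For the second bound, note that $L'\|\zeta_1-\zeta_2-r\|\ge G^{1/d}/H$. Any other rational with denominator at most $G_0$ is at distance at least $1/(2HG_0)$ from $\zeta_1-\zeta_2$, and $L'\ge G^{1/d}$.

For every $\zeta'$, submultiplicativity now gives
\[
\min_i\hgt_{L'}(\zeta_i-\zeta')^{-\lambda}\le\frac1{20K},\qquad
\min_i\hgt_L(\zeta_i-\zeta')^{-\lambda}\ge H^{-3\lambda}\max_i\hgt_{L'}(\zeta_i-\zeta')^{-\lambda}.
\]
Summing over $\zeta'$, we get
\[
Z_{I,j}(\zeta_i)\ge H^{-3\lambda}\big(Z_{J,j}(\zeta_1)+Z_{J,j}(\zeta_2)-\tfrac1{10}\big)\qquad(i=1,2).
\]
Since $H^{3\lambda}<1.1$, the smaller of $Z_{J,j}(\zeta_1)$ and $Z_{J,j}(\zeta_2)$ grows by a factor of at least $1.5$. So does one of $Y_J(\xi)$ and $Y_J(\theta)$. As $1.5/1.05>1.4$, the corresponding cluster is rising.
\end{proof}

\subsection{Trees}
Let $c_I^\ell$, $c_I^{\ge\ell}$ and $c_I^{\mathcal C}$ be the restrictions of $c_I$ to level $\ell$, to levels at least $\ell$, and to a cluster $\mathcal C$. Characters from distinct $I$-clusters have inner product at most $K^{-10}$ on $I$. All our vectors have $\ell^1$ norm $O(K)$. So vectors supported on disjoint families of $I$-clusters are orthogonal for $[\cdot,\cdot]_I$, up to $O(K^{-8})$. We write $\simeq$ for equality up to $O(\delta^2)$.

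For $I\subset J$, define
\[
V_J(I)=\sum_\ell\|c_I^\ell-c_J^\ell\|_I^2,\qquad
W_J(I)=\sum_{\mathcal C\text{ rising at }I}\|c_J^{\mathcal C}\|_I^2,\qquad
\Psi(I)=\sum_{\ell\ge0}\|c_I^{\ge\ell}\|_I^2.
\]
Note that $0\le\Psi\lesssim\log K$. Let $y_I$ be the restriction of $c_J$ to the clusters steady at $I$.

\begin{lemma}\label{l:energy}
We have $\|c_I-y_I\|_I^2\le V_J(I)+O(\delta^2)$. For every dyadic partition $\mathcal P$ of $J$,
\[
\E_{I\in\mathcal P}\big(V_J(I)+W_J(I)\big)\le8\big(\E_{I\in\mathcal P}\Psi(I)-\Psi(J)\big)+O(\delta^2).
\]
\end{lemma}

\begin{proof}
Since levels do not decrease, \eqref{e:normal} gives
\[
\E_{I\in\mathcal P}[c_I^{\ge\ell},c_J^{\ge\ell}]_I\simeq\E_{I\in\mathcal P}[c_I,c_J^{\ge\ell}]_I=[c_J,c_J^{\ge\ell}]_J\simeq\|c_J^{\ge\ell}\|_J^2.
\]
Thus the mean of $\sum_\ell\|c_I^{\ge\ell}-c_J^{\ge\ell}\|_I^2$ is $\simeq\E_{\mathcal P}\Psi-\Psi(J)$. As $c^\ell=c^{\ge\ell}-c^{\ge\ell+1}$, the mean of $V_J$ is at most four times this.

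Split $c_J^\ell=y_I^\ell+z_I^\ell$ into its steady and rising parts. At $I$, the vectors $c_I^\ell$ and $y_I^\ell$ have level $\ell$, while $z_I^\ell$ has higher level. Hence
\[
V_J(I)\simeq\|c_I-y_I\|_I^2+\sum_\ell\|z_I^\ell\|_I^2,
\]
which proves the first claim. The steady clusters are almost orthogonal on $I$ by Lemma \ref{l:levels}, so also
\[
W_J(I)\simeq\sum_\ell\|z_I^\ell\|_I^2+\Big(\sum_{\mathcal C}\|c_J^{\mathcal C}\|_I^2-\sum_\ell\|c_J^\ell\|_I^2\Big).
\]
The mean of the bracket over $\mathcal P$ is its value at $I=J$, which is $\simeq0$. Therefore $\E_{\mathcal P}W_J\le\E_{\mathcal P}V_J+O(\delta^2)$.
\end{proof}

Declare $I_0$ to be a \emph{top}. If $J$ is a top, its \emph{successors} are the maximal $I\subset J$ with $V_J(I)+W_J(I)>\tau^2$, and these are also tops. The \emph{tree} of $J$ consists of its subintervals that are not contained in a successor.

Apply Lemma \ref{l:energy} to the partition of $J$ into its successors and the remaining singletons. Multiply by $|J|$ and sum over the tops. The terms in $\Psi$ telescope, and the errors are absorbed because $\delta\le\tau^2$. We obtain
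\begin{equation}\label{e:tops}
\sum_{J\text{ a top}}|J|\lesssim\tau^{-2}\log(1/\delta)\,|I_0|.
\end{equation}

\subsection{Branches}
Call $I$ a boundary interval if $|I|<G$, or if $I\subset J$ and $|I|>|J|/G$ for some top $J$. Given a top $J$ and a subinterval $J'$ of length $|J|/G$, form a branch from the non-boundary intervals of the tree of $J$ that lie in $J'$. Every top is a boundary interval, so (a) follows from \eqref{e:tops}.

Let $I_*$ be a shortest member of a nonempty branch, and set $(\phi_1,\phi_2)=\check y_{I_*}$. Lemma \ref{l:levels} gives (b).

Let $I$ be any member of the branch. For a $J$-cluster $\mathcal C$, the modulus of $\check c_J^{\,\mathcal C}$ varies on $J'$ by $O(K^{12}/G)$. Hence $\sum_{\mathcal C}\big|\|c_J^{\mathcal C}\|_I^2-\|c_J^{\mathcal C}\|_{I_*}^2\big|\simeq0$. Now
\[
y_I-y_{I_*}=\sum_{\substack{\mathcal C\text{ steady at }I\\ \text{rising at }I_*}}c_J^{\mathcal C}\ -\sum_{\substack{\mathcal C\text{ steady at }I_*\\ \text{rising at }I}}c_J^{\mathcal C}.
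\]
Within each sum the clusters are more than $K^{10}/|I|$ apart, by Lemma \ref{l:levels} and because $|I_*|\le|I|$. Therefore
\[
\|y_I-y_{I_*}\|_I^2\lesssim W_J(I_*)+W_J(I)+\delta^2\lesssim\tau^2.
\]
By Lemma \ref{l:energy}, $\|c_I-y_{I_*}\|_I\lesssim\tau$. Taking $(h_1,h_2)=\check c_I-\check y_{I_*}$ gives (c), and Proposition \ref{p:branches} is proved.

\section{Compressing Scales}\label{s:compress}

Let $L_1\le L_2\le\cdots$ be powers of two, none repeated more than $C_0$ times. Let $K_k:\Z^2\to\mathbb C$ be supported in $[-L_k,L_k]^2$, and put
\[
A_k(f,g)=\sum_{m}K_k(m)\,T^{m_1}f\cdot T^{m_2}g,\qquad\widehat K_k(\xi,\theta)=\sum_mK_k(m)e(m_1\xi+m_2\theta).
\]

\begin{theorem}\label{t:abstract}
Let $p>2$ and $C_0\ge1$. Suppose that the following hold for all $k$, and for all $f,g$ on $\Z$ supported in an interval of length $L=16L_k$.
\begin{enumerate}
\item[(A)] $\|A_k(f,g)\|_p\le C_0\min(\|f\|_2\|g\|_\infty,\|f\|_\infty\|g\|_2)$ and $\|A_k(f,g)\|_{p/2}\le C_0\|f\|_2\|g\|_2$.
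\item[(B)] If $t\ge2$, $L_k\ge\exp(t^{C_0})$, $\|f\|_2,\|g\|_2\le1$ and $\min(\|f\|_u,\|g\|_u)\le\exp(-t^{C_0})$, then $\|A_k(f,g)\|_1\le e^{-t}$.
\item[(C)] If $R\ge2$, $k\le k'$, $L_k\ge R^{C_0}$, and $(\xi,\theta)$ is not $R^{C_0}$-critical between $L_k$ and $L_{k'}$, then $|\widehat K_k(\xi,\theta)-\widehat K_{k'}(\xi,\theta)|\le1/R$.
\end{enumerate}
Then for $1$-bounded $f,g$ on $X$, the sequence $A_k(f,g)$ converges almost surely, and
\[
\big\|\sup_k|A_k(f,g)|\big\|_{L^1(X)}\lesssim1.
\]
The constant depends only on $p$, $C_0$, $d$ and the $a_j,b_j$.
\end{theorem}

We first work on $\Z$. Fix $1$-bounded $f,g$ and an index $k_*$, and let $I_0=[0,L_{k_*})$. A \emph{cell} is a pair $(k,I)$, where $k\le k_*$ and $I\subset I_0$ is dyadic of length $L_k$. The cells form a tree with root $(k_*,I_0)$, in which $(k',I')$ lies above $(k,I)$ if $k'>k$ and $I'\supset I$.

A \emph{family} $\FF$ is a set of cells containing the root. Its \emph{mass} is $\sum_{\FF}|I|/|I_0|$. For $x\in I_0$, set $A_k^\FF(x)=A_{k'}(f,g)(x)$, where $k'\ge k$ is least such that some $(k',I)\in\FF$ has $x\in I$. Define $\gamma$ by $5\gamma=1/2-1/p$.

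\begin{lemma}\label{l:compress}
Let $M$ be sufficiently large. Every family $\FF$ of mass at most $M$ contains a family $\FF'$ of mass at most $M^{1-\gamma}$ such that
\[
\E_{I_0}\max_k|A_k^\FF-A_k^{\FF'}|\le M^{-\gamma}.
\]
\end{lemma}

\begin{proof}
Consider the three grids $\{2^n([0,1)+l+(-1)^n\alpha):n\ge0,\ l\in\Z\}$, where $\alpha\in\{0,\frac13,\frac23\}$. In each grid, apply Proposition \ref{p:branches} to the intervals of length $16|I_0|$ that meet $I_0$, with
\[
\tau=M^{\gamma-1/2},\qquad\delta=\exp(-(10\log M)^{C_0}),\qquad C_1=40C_0.
\]
Let $E$ be the union of the exceptional sets.

\emph{The family $\FF'$.} For each cell $(k,I)$, at least two of the grids contain an interval $I^\alpha\supset3I$ of length $16L_k$. Given a cell of $\FF$ other than the root, let $(\hat k,\hat I)$ be the nearest cell of $\FF$ above it. Choose a grid that serves both, so that $I^\alpha\subset\hat I^\alpha$. \emph{Mark} $(k,I)$ if a boundary interval $J$ of this grid satisfies $I^\alpha\subset J\subset\hat I^\alpha$.

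For a given $x$, each $J\ni x$ marks at most $C_0+1$ of the cells containing $x$. By (a), the marked cells have mass $O(M^{1-2\gamma}\log^CM)$.

Let $D=\lceil M^{2\gamma}\rceil$. Sort the cells of $\FF$ by their depth in $\FF$ modulo $D$, and choose a class of mass at most $M/D$. Let $\FF'$ consist of this class, the marked cells and the root. Its mass is at most $M^{1-\gamma}$. For every $k$ and $x$, the difference $A_k^\FF(x)-A_k^{\FF'}(x)$ is a sum of at most $D$ increments $(A_l-A_{\hat l})(f,g)(x)$, each belonging to an unmarked cell $(l,I)$ with $x\in I$.

\emph{Unmarked increments.} For an unmarked cell $(k,I)$, the intervals $I^\alpha$ and $\hat I^\alpha$ lie in one branch. By (b) and (C) with $R=\delta^{-7}$, the polynomials of this branch satisfy
\[
|A_k(\phi_1,\phi_2)-A_{\hat k}(\phi_1,\phi_2)|\le\delta\quad\text{everywhere.}
\]
Next consider any cell $(k,I)\in\FF$ and any grid for which $I^\alpha$ exists, lies in a branch, and is not contained in $E$. Define $\mathcal E=(A_k(f,g)-A_k(\phi_1,\phi_2))1_I$. This function depends only on the cell and the grid. By (c), on $I$ we have
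\[
\mathcal E=\big[A_k(h_1,g)+A_k(f,h_2)\big]-A_k(h_1,h_2)+\big[A_k(u_1,g-h_2)+A_k(\phi_1,u_2)\big].
\]
By (A) and (B), the three terms are $O(\tau)$ in $L^p(I)$, $O(\tau^2)$ in $L^{p/2}(I)$, and $O(M^{-10})$ in $L^1(I)$. Bound their maxima over all cells and grids by $\ell^p$, $\ell^{p/2}$ and $\ell^1$ sums. Since the mass is at most $M$,
\[
\E_{I_0}\max|\mathcal E|\lesssim M^{1/p}\tau+M^{2/p}\tau^2+M^{-9}\lesssim M^{-4\gamma}.
\]

Off $E$, every unmarked increment is at most $2\max|\mathcal E|+\delta$. On $E$, (A) and Cauchy--Schwarz give $\E_{I_0}1_E\max_k|A_k^\FF|\lesssim(\delta M)^{1/2}$, and likewise for $\FF'$. The total is $O(DM^{-4\gamma})=O(M^{-2\gamma})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:abstract}]
Let $M$ be large, and put $M_i=M^{(1-\gamma)^{-i}}$. The family of all cells has mass at most $M_i$ for some $i$. Apply Lemma \ref{l:compress} with $M_i,M_{i-1},\dots,M_1$ in turn. We obtain a family $\FF$ of mass at most $M$ with
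\[
\E_{I_0}\max_{k\le k_*}|A_k(f,g)-A_k^\FF|\le\sum_{i\ge1}M_i^{-\gamma}\lesssim M^{-\gamma}.
\]
Taking $M$ fixed and using (A) on each cell of $\FF$, we get $\E_{I_0}\max_{k\le k_*}|A_k(f,g)|\lesssim1$.

The sequence $A_k^\FF(x)$ changes value at most $M$ times on average. So the points of $I_0$ at which $(A_k(f,g))_{k\le k_*}$ makes more than $M^2$ successive jumps of size $\epsilon$ have density $O(M^{-1}+\epsilon^{-1}M^{-\gamma})$.

Apply both estimates to the sequences $f(T^nz)$ and $g(T^nz)$, and integrate over $z\in X$. Let $k_*\to\infty$, and then $M\to\infty$. This gives the maximal inequality, and shows that the number of $\epsilon$-jumps is almost surely finite for each $\epsilon>0$.
\end{proof}

\section{From Slices to Weights}\label{s:proof}

The theorems follow from an estimate for one slice.

\begin{proposition}\label{p:key}
Let $P_1,P_2,\sigma$ be as in Theorem \ref{t:main}. Let $v$ be a $Q$-slice, $|\omega|\le Q^4$, and $|f|,|g|\le1$. Fix an integer $D\ge1$, and restrict $N$ to the numbers $\lfloor2^{k/D}\rfloor$. Then $B_N^{v,\omega}(f,g)$ converges almost surely, and
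\[
\Big\|\sup_{N\ge(2Q)^C}|B_N^{v,\omega}(f,g)|\Big\|_{L^1(X)}\lesssim_DQ^{-c}.
\]
\end{proposition}

\begin{proof}[Proof for distinct leading coefficients]
Enumerate the permitted scales as $N_k$, and choose powers of two $L_k\approx N_k^d$ that bound $|P_1|$ and $|P_2|$ on $[N_k]$. Let $A_k=Q^{c/2}B_{N_k}^{v,\omega}$, with $c$ as in Lemma \ref{l:decay}. We verify the hypotheses of Theorem \ref{t:abstract}, with $C_0$ independent of $Q$, $v$ and $\omega$.

Lemma \ref{l:decay} gives (A). It also shows that the norm of $A_k$ from $L^2\times L^2$ to $L^1$ is $O(Q^{-c/2})$. Testing on characters gives the same bound for $\widehat K_k$. So we may assume $Q\le e^{O(t)}$ in (B), and $Q\le R^{O(1)}$ in (C).

The weight $e(\omega n/N)v(n)$ is a combination of indicators of progressions, with total mass $O(Q^C)$. Hence (B) follows from duality and Proposition \ref{p:inverse}, applied to both orderings $(P_1,P_2,0)$ and $(P_2,P_1,0)$.

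For (C), let $\zeta_j=a_j\xi+b_j\theta$. We may assume that one of the two multipliers exceeds $1/(2R)$ in size. Expanding $v$ and using Weyl's inequality, we find rationals $r_j$ with denominators $R^{O(1)}$ such that $\|\zeta_j-r_j\|\le R^{O(1)}L_k^{-j/d}$. If $C_0$ is large, non-criticality forces $\|\zeta_j-r_j\|<R^{-C_0}L_{k'}^{-j/d}$. We may then replace $\zeta_j$ by $r_j$ at both scales. What remains is the average of $e(\omega n/N)$ against a fixed function of period and size $R^{O(1)}$ for each frequency of $v$. Thus both multipliers equal the same constant, up to $O(R^{O(1)-C_0/d})$.
\end{proof}

The case of equal leading coefficients is proved in \S\ref{s:rest}.

\begin{proof}[Proof of Theorem \ref{t:main}]
A slice $v$ is bounded, and each sequence $\lfloor2^{k/D}\rfloor$ contains the powers of two. Letting $D\to\infty$, we see that $B_N^v(f,g)$ converges almost surely along all integers $N$.

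Let $w_{Q,M}$ be the part of $w_{\le M}$ with frequencies in $\RR_Q$. We claim that, for $|f|,|g|\le1$ and with $N$ ranging over all integers,
\begin{equation}\label{e:max}
\Big\|\sup_{N\ge(2Q)^C}\ \sup_M|B_N^{w_{Q,M}}(f,g)|\Big\|_{L^1(X)}\lesssim Q^{-c}.
\end{equation}
Let $2^{k-1}<N\le2^k$. Regard $1_{n\le N}$ as a function of $n/2^k\in\mathbb T$, and replace it by its Fej\'er mean of degree $Q^4$. This changes the average by $O(1/Q)$. Also expand $1_{q\le M}$, for $q\in[Q]$, in the characters $e(lq/Q)$ with $|l|\le Q/2$. The coefficient of $e(\omega n/2^k)e(lq/Q)$ is $O((1+|\omega|)^{-1}(1+|l|)^{-1})$, uniformly in $N$ and $M$. Multiplying $S(a/q)$ by $e(lq/Q)$ preserves its size. So Proposition \ref{p:key} with $D=1$ gives \eqref{e:max}.

Now put $M_k=M(2^k)$ and $\theta_k=w-w_{\le M_k}$. For $2^{k-1}<N\le2^k$,
\begin{equation}\label{e:split}
B_N^w(f,g)=B_N^{\theta_k}(f,g)+\sum_{Q<2M_k}B_N^{w_{Q,M_k}}(f,g).
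\end{equation}
In both cases of the theorem, the exponent $p$ of Lemma \ref{l:gvn} satisfies $Ap>1$. That lemma shows that the first term tends to zero almost surely.

Fix $r=a/q$. Lemma \ref{l:gvn} with $f=g=1$ shows that
\[
\E_{n\in[2^k]}w(n)e(-rn)=S(r)1_{q\le M_j}+o(1)\qquad\text{for both }j=k\text{ and }j=k+1.
\]
Hence $S(r)1_{q\le M_k}$ is eventually constant. So is $w_{Q,M_k}$ for each fixed $Q$, and each term of the sum in \eqref{e:split} therefore converges. Since $M_k=2^{o(k)}$, all the terms have $N\ge(2Q)^C$ once $k$ is large. By \eqref{e:max}, they are dominated by an almost surely convergent series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:poly}]
By partial summation it suffices to treat the weights $1$ and $\Lambda$. Both are admissible, by Proposition \ref{p:primes}. Theorem \ref{t:main} covers equal positive degrees. Taking $g=1$ there covers the case in which one polynomial is constant. Distinct positive degrees are covered by \cite{KMPWW} and \cite{MWW}.
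\end{proof}

\begin{proof}[Proof of Theorem \ref{t:range}]
We may assume $p,q<\infty$. Choose $\tilde p<p$ and $\tilde q<q$ close to $p$ and $q$, and put $\rho=2j/(2j-1)$ with $j$ large. By Lacey's theorem and transference \cite{La,DTT}, the operator $\sup_N(\E_{n\in[N]}|T^{an}f\cdot T^{bn}g|^\rho)^{1/\rho}$ maps $L^{\tilde p}\times L^{\tilde q}$ to $L^{1/2}(X)$.

Let $f^\lambda,g^\lambda$ be the truncations at height $\lambda$. The tails have norm $O(\lambda^{-c})$ in $L^{\tilde p}$ and $L^{\tilde q}$. By H\"older's inequality there is a function $G_\lambda$ such that, for every weight $\theta$ and every $N$,
\[
|B_N^\theta(f,g)-B_N^\theta(f^\lambda,g^\lambda)|\le\|\theta\|_{L^{2j}[N]}\,G_\lambda,\qquad\|G_\lambda\|_{L^{1/2}(X)}\lesssim\lambda^{-c}.
\]

Use \eqref{e:split} with $w=\Lambda$. Letting $\lambda\to\infty$ shows that each fixed slice gives convergent averages. By Lemma \ref{l:slice}, the slices have $L^{2j}$ norm $O(\log^C(2Q))$. Taking $\lambda$ to be a small power of $Q$ therefore extends \eqref{e:max} to $f,g$, with $L^{1/2}$ in place of $L^1$. For the term $\theta_k$, take $\lambda=k^{A/4}$ and use Proposition \ref{p:primes} with $A$ large. The resulting bounds for $\|\cdot\|_{L^{1/2}}^{1/2}$ are summable in $Q$ and in $k$. So $B_N^\Lambda(f,g)$ converges almost surely.

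The proper prime powers contribute a weight of $L^{2j}[N]$ norm $O(N^{-c})$, which is negligible. Partial summation finishes the proof.
\end{proof}

\section{The Remaining Case: Equal Leading Coefficients}\label{s:rest}

It remains to prove Proposition \ref{p:key} for $P_1=P$ and $P_2=P+\tilde P$, where $d'=\deg\tilde P<d$. If $\tilde P$ is constant, apply the previous case to the pair $(P,2P)$ and the functions $f\cdot T^{\tilde P}g$ and $1$. So let $1\le d'<d$, and let $\alpha,\alpha'$ be the leading coefficients of $P,\tilde P$. Here the relevant frequencies of $g$ lie near rationals, and we follow the scheme of \cite{KMT}.

Fix $f$ and write $B_Ng=B_N^{v,\omega}(f,g)$. Operator norms are taken on $\ell^2(\Z)$ and maximized over $1$-bounded $f$. By transference they bound the norms on $L^2(X)$.

Fix a smooth $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. Let $\Pi[\RR,\varphi,L]$ be the operator with multiplier $\sum_{r\in\RR}\varphi(L(\xi-r))$, where $T$ has multiplier $e(\xi)$. For $H$ a power of two, put $\Pi_H^j=\Pi[\RR_{\le H},\chi(\cdot/H),N^j]$, and put $\Pi_{1/2}^j=0$.

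\subsection{Minor Arcs}

\begin{lemma}\label{l:minor}
For $N\ge(2QH)^C$,
\[
\|B_N\|\lesssim Q^{-c},\qquad\|(1-\Pi_H^d)B_N\|+\|B_N(1-\Pi_H^{d'})\|\lesssim Q^CH^{-c}.
\]
\end{lemma}

\begin{proof}
The first bound follows from the proof of Lemma \ref{l:decay} at the triple $(\frac12,0,\frac12)$, which needs only $\deg P_2=d$.

For the second we use two results of \cite{KMPWW}. One is the multilinear Weyl inequality. Let $R_1,\dots,R_k$ be integer polynomials of distinct positive degrees, with $k\in\{2,3\}$. Suppose that, for some $i$, the Fourier transform of $F_i$ in the $i$th variable vanishes within $HN^{-\deg R_i}$ of $\RR_{\le H}$. Then
\[
\Big\|\E_{n\in[N]}\prod_iF_i(x+R_i(n)\mathbf e_i)\Big\|_{\ell^{4/k}(\Z^k)}\lesssim(H^{-c}+N^{-c})\prod_i\|F_i\|_{\ell^4(\Z^k)}.
\]
The other is the Ionescu--Wainger theorem for canonical fractions. It states that $\Pi_H^j$ has norm $O_{q,\epsilon}(H^\epsilon)$ on $\ell^q$, for $1<q<\infty$ and $N\ge(2H)^{C_q}$.

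The form $\sum h\,B_Ng$ is a sum of at most $Q^2$ bounded multiples of
\[
\sum_yf(y)\,\E_{n\in[N]}\,e(\beta n)\,g(y+\tilde P(n))\,h(y-P(n)),\qquad\beta\in\RR_Q+\omega/N.
\]
Suppose first that $f$ is supported in an interval of length $L=N^d$, and normalize sums and norms by $L$. If $d'\ge2$, use the polynomials $(n,\tilde P,-P)$. Lift the functions by $y=x_2+x_3$, write $e(\beta n)=e(\beta(x_1+n))e(-\beta x_1)$, and truncate each of the lifts of $g,h$ to a long box in the two variables in which it is not shifted. If $d'=1$, absorb $e(\beta n)$ by modulating $f$ and $g$, which costs a factor $O(Q^4)$ in $H$.

In either case the form is $O(Q^CH^{-c}\|g\|_4\|h\|_4)$ when $\hat g$ or $\hat h$ vanishes on its major arcs. By \eqref{e:improve}, it is always $O(Q^2\|g\|_{q_0}\|h\|_{q_0})$. Insert $\Pi_{2H}^j-\Pi_H^j$ in the relevant slot, or $1-\Pi_H^j$ at the largest permitted $H$. Interpolating to $\ell^2\times\ell^2$ and summing over $H$ gives the bound. Finally, these kernels decay rapidly beyond distance $N^d/H$, so a partition of $\Z$ into intervals of length $N^d$ removes the restriction on $f$.
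\end{proof}

The difference $\Pi_H^j-\Pi_{H/2}^j$ is the sum of two operators $\Pi[\RR,\varphi,N^j]$. They come from the \emph{arithmetic} block $(\RR_H,\chi(\cdot/H))$ and the \emph{annular} block $(\RR_{\le H/2},\chi(\cdot/H)-\chi(2\,\cdot/H))$. Take blocks $(\RR,\varphi)$ and $(\RR',\varphi')$ of sizes $H$ and $H'$. Put $R=2QHH'$ and
\[
X_N=\Pi[\RR,\varphi,N^d]\,B_N\,\Pi[\RR',\varphi',N^{d'}].
\]
Let $N_0=R^C$ with $C$ a large integer, and let $L_0=N_0^{2d}$. For $N\ge N_0$, Lemma \ref{l:minor} gives $\|X_N\|\lesssim R^{-c}$. The same holds for any bounded multipliers with the same supports.

By Lemma \ref{l:minor}, the sum of the pieces with $H,H'\le N^{c'}$ differs from $B_N$ by $O((QN)^{-c})$ in norm. This is summable over our scales. Taking $c'$ small, it suffices to show that each $X_Ng$ converges almost surely, and that
\begin{equation}\label{e:goal}
\Big\|\sup_{N\ge L_0^2}|X_Ng|\Big\|_{L^2(X)}\lesssim R^{-c}.
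\end{equation}

\subsection{Major Arcs}
Let $\mathfrak S(r,r')$ be the mean value of the periodic function $v(n)e(rP(n)+r'\tilde P(n))$. Define
\[
Ug=\sum_{r\in\RR,\ r'\in\RR'}\mathfrak S(r,r')\,\Pi[\{r\},\chi,L_0]\big(f\cdot\Pi[\{r'\},\chi,L_0]g\big).
\]
Put $\varphi_y(s)=\varphi(s)e(\alpha y^ds)$ and $\varphi_y'(s)=\varphi'(s)e(\alpha'y^{d'}s)$. Splitting $n$ into residue classes and replacing Riemann sums by integrals, we find that, uniformly on $X$,
\begin{equation}\label{e:model}
X_Ng=\int_0^1e(\omega y)\,\Pi[\RR,\varphi_y,N^d]\,U\,\Pi[\RR',\varphi_y',N^{d'}]g\,dy+O(R^{O(1)}/N).
\end{equation}
For each $y$, the inner average converges boundedly almost surely, by Birkhoff's theorem. The operator $U$ preserves such convergence. So does the outer average, by Birkhoff's theorem and the maximal ergodic theorem. Hence $X_Ng$ converges almost surely.

In the same way, $U$ differs by $O(1/R)$ in norm from $\Pi[\RR,\chi,L_0]B_{N_0}\Pi[\RR',\chi,L_0]$ with $\omega=0$. Put $\beta=\|U\|+1/R$. If the right block is arithmetic, Lemma \ref{l:minor} gives $\beta\lesssim(QH')^{-c}$. If both blocks are arithmetic, it gives $\beta\lesssim R^{-c}$.

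Now split $\varphi'=\varphi'(0)\chi(L_0\,\cdot)+\varphi''$. The function $\varphi''$ is supported in $1/L_0\le|s|\le2R$, so its multipliers have overlap $O(\log R)$ as $N$ varies. A square sum shows that it contributes $O(R^{-c})$ to \eqref{e:goal}. This disposes of annular right blocks, for which $\varphi'(0)=0$.

For an arithmetic right block, apply \eqref{e:model} to $\chi(L_0\,\cdot)$. Up to a uniform error $O(1/R)$, what remains is $\Theta_NUg_N$, where
\[
g_N=\Pi[\RR',\chi,L_0N^{d'}]g,\quad\Theta_N=\Pi[\RR,\hat\kappa,N^d],\quad\hat\kappa(s)=\varphi(s)\int_0^1e(\omega y+\alpha y^ds)\,dy.
\]
The function $\kappa$ is the convolution of $\check\varphi$ with a compactly supported density bounded by $C|x|^{1/d-1}$. It thus has an even decreasing majorant with integral $O(1)$ and height $O(R)$. If the left block is annular, then $\check\varphi$ has mean zero, and $\|\kappa\|_{L^1}\lesssim Q^4H^{-1/d}$.

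Put $\varpi=\|\kappa\|_{L^1}^{1/3}+1/R$. In every case $\varpi\beta\lesssim R^{-c}$. So it suffices to prove
\begin{equation}\label{e:last}
\big\|\sup_N|\Theta_NUg_N|\big\|_{L^2(X)}\lesssim\varpi\beta\log^2R.
\end{equation}

\subsection{Small and Large Scales}
Let $W=L_0\cdot R!$. There are $O(R^2)$ scales $N\le W^{10}$. Each member of a chain of $O(R^2)$ nested orthogonal projections is a sum of projections, at most one from each of $O(\log R)$ fixed orthogonal families. This is the Rademacher--Menshov decomposition.

The operator $\Theta_N$ is $\hat\kappa(0)$ times the spectral projection onto $\RR+[-N^{-d},N^{-d}]$, plus an error whose square function has norm $O(\varpi\log R)$. Hence $\Theta^*=\sup_{N\le W^{10}}|\Theta_N\,\cdot\,|$ has norm $O(\varpi\log R)$ on $L^2(X)$. Likewise, $g_N$ is given by nested projections of $g$, up to a bounded square function. Applying $\Theta^*U$ to this decomposition gives \eqref{e:last} for $N\le W^{10}$.

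For $N>W^{10}$, put $U'=\Pi[\RR,\chi,W^2]U$. Then $\Theta_NU=\Pi[W^{-1}\Z/\Z,\hat\kappa,N^d]\,U'$. By Poisson summation, the first factor is an average of powers of $T^W$ against a dilate of $\kappa$. H\"older's inequality and the maximal ergodic theorem for $T^W$ on $L^{4/3}$ give
\[
\big\|\sup_N|\Theta_NUg_N|\big\|_{L^2}\lesssim\varpi\,\big\|\sup_N|U'g_N|\big\|_{L^2}.
\]

We bound the last norm by Bourgain's chaining argument \cite{B89}. Write $g_N=\sum_{r'\in\RR'}g_{N,r'}$ according to the terms of the multiplier. For $z\in X$ and $x\in[W^3]$,
\[
U'g_N(T^xz)=\sum_{r'}g_{N,r'}(z)\,u_{z,r'}(x)+O(1/R).
\]
Here $u_{z,r'}$ is the image of $e_{r'}$ under the version of $U'$ on $\Z$ built from the sequence $f(T^nz)$. We have $|u_{z,r'}|\le R^C$. Truncating $\sum a_{r'}e_{r'}$ to $[-W^3,2W^3]$ also gives
\[
\Big\|\sum_{r'}a_{r'}u_{z,r'}\Big\|_{L^2[W^3]}\lesssim\beta\|a\|_{\ell^2}.
\]
Let $\mathcal N_\lambda(z)$ count the $\lambda$-jumps of the vector $(g_{N,r'}(z))_{r'}$ in $\ell^2$. L\'epingle's inequality for Hilbert space valued averages (see \cite[\S5.3]{FK}) and orthogonality give $\|\lambda\mathcal N_\lambda^{1/2}\|_{L^2(X)}\lesssim1$.

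Let $a(z)$ be this vector at the first scale, and chain through $\lambda$-nets for dyadic $\lambda$. Bounding the largest link at each level by a square sum, we obtain
\[
\Big\|\sup_N|U'g_N(T^xz)|\Big\|_{L^2_x[W^3]}\lesssim\frac1R+\beta\Big(\|a(z)\|_{\ell^2}+\sum_{R^{-C}\le\lambda\le R^C}\lambda\,\mathcal N_\lambda(z)^{1/2}\Big).
\]
The $L^2(X)$ norm of the right side is $O(\beta\log R)$. This proves \eqref{e:last}, and with it Proposition \ref{p:key}. \qed

\end{document}
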